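\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bg}{\mathbf g}
\newcommand{\maP}{\mathcal P}
\newcommand{\maE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[A sharp condition for unique continuation]{A sharp condition for unique continuation for the Stokes, Lam\'e and plate equations with variable coefficients}
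\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the moduli of continuity of the viscosity, or of the shear modulus, that guarantee unique continuation for the Stokes system and the isotropic Lam\'e system. In every dimension $d\geq2$, they are exactly the moduli $\omega$ with $\int_0^1 dr/\omega(r)=\infty$. The same threshold holds for the isotropic Kirchhoff plate. Sufficiency is proved by decoupling each system into two first-order equations. For necessity, we combine the stream function and the stress function into one complex potential and construct a nonzero planar solution that vanishes in a half-plane. In particular, unique continuation fails in two dimensions for coefficients that are H\"older continuous of every order less than one, although it holds for scalar planar equations with bounded measurable coefficients.
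\end{abstract}

\maketitle

\section{Introduction}

This paper concerns unique continuation for the system
\begin{equation}\label{sys}
-\dv\big(2\mu\,\varepsilon(\bu)\big)+\nabla p=\bg\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^d$, $d\geq2$, is a connected open set, $\varepsilon(\bu)=\frac12(\nabla\bu+\nabla\bu^T)$, and $\mu$ is a positive function. The system is closed by one of the relations
\begin{equation}\label{close}
\text{(S)}\quad\dv\bu=0,\qquad\qquad\text{(L)}\quad p=-\lambda\dv\bu .
\end{equation}
The first gives the Stokes system with viscosity $\mu$, and the second gives the Lam\'e system of isotropic elasticity. For $d=2$, we also consider the Kirchhoff plate equation
\begin{equation}\label{plate}
\dv\dv\Big(a\dev\nabla^2w+\frac b2(\Delta w)I\Big)=0\quad\text{in }\Omega ,
\end{equation}
where $\dev$ is the trace-free part of a matrix. A plate with bending stiffness $K$ and Poisson ratio $\nu$ has $a=K(1-\nu)$ and $b=K(1+\nu)$. We say that \eqref{sys}--\eqref{close} with $\bg=0$, or \eqref{plate}, has the \emph{unique continuation property} (UCP) if a solution $\bu$, or $w$, that vanishes in a nonempty open subset must vanish in $\Omega$. This property underlies Runge approximation and the detection of obstacles from boundary measurements. The question is how much regularity of the coefficients it requires.

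For scalar elliptic equations $\dv(A\nabla u)=0$, the answer depends on the dimension. If $d\geq3$, Lipschitz continuity of $A$ is sufficient \cite{AKS}, while H\"older continuity is not \cite{Plis63,Miller}. Mandache \cite{Mandache} gave counterexamples for moduli of continuity $\omega$ that violate Osgood's condition
\begin{equation}\label{osgood}
\int_0^1\frac{dr}{\omega(r)}=\infty ,
\end{equation}
and the converse direction is the subject of recent work of Jeznach \cite{Jeznach}. If $d=2$, the theory of quasiconformal maps yields the UCP for all real, bounded and measurable coefficients \cite{BN,Al}.

Much work has been devoted to lowering the regularity needed for the Lam\'e system; see, e.g., \cite{DR,AITY,AM}, and see \cite{FL} for the Stokes system. In the plane, strong unique continuation was proved for Lipschitz coefficients by Lin and Wang \cite{LW}, and for Lipschitz $\mu$ and bounded $\lambda$ by Escauriaza \cite{Es}. The latter result was extended to all dimensions by Lin, Nakamura, Uhlmann and Wang \cite{LNUW}; see also \cite{KLW}. Davey, Lin and Wang \cite{DLW} treated $\mu\in W^{2,s}$, $s>4/3$, in the plane. These results leave open whether the planar systems need any regularity of $\mu$ at all. The UCP is known to fail for some elliptic equations of higher order and some general elliptic systems \cite{Plis61,Rosay}. However, the isotropic systems are far more rigid, and to our knowledge no counterexample was known for them in dimension two or three, even with bounded measurable coefficients.

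Our starting point is the decoupling that Li, Wickramasinghe and Yin \cite{LWY} used to compute clamped plates. They replace the biharmonic equation by a chain of Stokes and Poisson problems, linked by the relation between a velocity and its stream function. We use this idea in both directions. To prove uniqueness, we decouple \eqref{sys} into an equation for the pressure and the vorticity, followed by an equation that recovers $\bu$ from its curl and divergence. Related reductions underlie \cite{AITY,LNUW}. To disprove uniqueness, we return from the Stokes system to its potentials. The correspondence between plates and planar flows of variable viscosity was also used, for an inverse problem, in \cite{LUW}.

We first show that \eqref{osgood} is sufficient. If $\mu$ has a modulus of continuity satisfying \eqref{osgood}, then the Stokes and Lam\'e systems have the UCP in every dimension, with $\lambda$ only bounded and measurable (Theorem \ref{thm-ucp}). This covers log-Lipschitz coefficients, for example. The proof uses Carleman weights defined by a differential equation involving $\omega$, a device that we take from the work of Del Santo and Prizzi \cite{DP} on parabolic equations.

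We then show that \eqref{osgood} is necessary, already in the plane. For every modulus violating it, we construct a coefficient with this modulus, uniformly close to a constant, and a $C^2$ solution whose support is a half-plane (Theorem \ref{thm-counter}). Thus \eqref{osgood} is the exact threshold for both systems in all dimensions, and for plates (Corollary \ref{cor-main}).

The construction follows the scheme of \cite{Plis63,Miller,Mandache}, in which the frequency of a solution is raised across infinitely many thin layers. As in Meshkov's example \cite{Meshkov}, the coefficients are left unperturbed where two modes cancel. The new difficulty is that only one scalar coefficient is available, so that the error of an approximate solution cannot be absorbed pointwise. We remove it by an oscillatory expansion, followed by an exact gluing in the spirit of Corvino \cite{Corvino}.

The paper has the following structure. Section \ref{sec-2} contains the decoupled formulations. In Section \ref{sec-3}, we prove unique continuation under \eqref{osgood}. In Section \ref{sec-4}, we construct the counterexamples. Section \ref{sec-5} states the resulting characterization and gives examples. An auxiliary right inverse is constructed in Appendix \ref{app}.

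The letter $C$ denotes positive constants that may change from line to line. They never depend on the parameters $\gamma,\tau_0$ of Section \ref{sec-3} or on the large integers $N,M,n$ of Section \ref{sec-4}.

\section{The equations and their decoupled formulations}\label{sec-2}

\subsection{Notation and assumptions}

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes exactly at $0$. Concavity implies that $\omega(r)/r$ is nonincreasing. We write $f\in C^\omega$ if $|f(x)-f(x')|\leq C\omega(|x-x'|)$, and $f\in C^\omega_{\rm loc}(\Omega)$ if this holds on compact subsets of $\Omega$. The ball of radius $r$ about the origin is denoted by $B_r$.

All coefficients are real, bounded and measurable. The function $\mu$, the function $\lambda+2\mu$ in case (L), and the functions $a,b$ in \eqref{plate} are bounded below by positive constants, unless we explicitly allow $b=0$. The equations are understood in the sense of distributions, with $\bu\in H^1_{\rm loc}$, $p,\bg\in L^2_{\rm loc}$ and $w\in H^2_{\rm loc}$.

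\subsection{Decoupling into first-order equations}

Let $e_1,\dots,e_d$ generate the real Clifford algebra with $e_je_k+e_ke_j=-2\delta_{jk}$. We give it the Euclidean norm in which the ordered products of distinct generators, together with $1$, are orthonormal. Left multiplication by a unit vector is then a skew-symmetric isometry. The Dirac operator $D=\sum_je_j\pa_j$ satisfies $D^2=-\Delta$, and
\begin{equation}\label{Dgrad}
\|Df\|_{L^2}=\|\nabla f\|_{L^2}\qquad\forall f\in H^1(\R^d).
\end{equation}
We identify $\bu$ with $\sum_ju_je_j$. Then
\[
D\bu=-\dv\bu+\curl\bu,\qquad\curl\bu:=\sum_{j<k}(\pa_ju_k-\pa_ku_j)e_je_k .
\]

\begin{lemma}\label{lem-dec}
Let $(\bu,p)$ solve \eqref{sys}--\eqref{close}, and define
\[
G=\mu(\curl\bu-2\dv\bu)+p,\qquad T_j=e_j(\curl\bu-2\dv\bu)+2\sum_k\varepsilon_{jk}(\bu)e_k .
\]
Then, for every locally Lipschitz function $\tilde\mu$,
\begin{align}
DG&=\bg+\sum_j\pa_j\big((\mu-\tilde\mu)T_j\big)+\sum_j(\pa_j\tilde\mu)T_j,\label{dec1}\\
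|D\bu|&\leq C|G|.\label{dec2}
\end{align}
\end{lemma}

\begin{proof}
Substituting $\nabla p$ from \eqref{sys} gives $DG=\bg+\sum_j\pa_j(\mu T_j)$. Since $D^2=-\Delta$, we have $D\curl\bu=-\Delta\bu+\nabla\dv\bu$, and hence
\[
\sum_j\pa_jT_j=(-\Delta\bu-\nabla\dv\bu)+(\Delta\bu+\nabla\dv\bu)=0 .
\]
It follows that $\sum_j\pa_j(\tilde\mu T_j)=\sum_j(\pa_j\tilde\mu)T_j$, which proves \eqref{dec1}. The bivector part of $G$ is $\mu\curl\bu$. In case (S) we have $\dv\bu=0$, and in case (L) the scalar part of $G$ is $-(\lambda+2\mu)\dv\bu$. This proves \eqref{dec2}.
\end{proof}

\subsection{Potentials in the plane}

For $d=2$, we write
\[
z=x+iy,\qquad\pa=\tfrac12(\pa_x-i\pa_y),\qquad\db=\tfrac12(\pa_x+i\pa_y),
\]
and identify vectors with complex numbers, so that $u=u_1+iu_2$. We identify a trace-free symmetric matrix $S$ with $s=S_{11}+iS_{12}$. For real $f$, we then have
\begin{equation}\label{dict}
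\nabla f=2\db f,\quad\dv\bu=2\re\pa u,\quad\dv S=2\pa s,\quad\dev\varepsilon(\bu)=\db u,\quad\dev\nabla^2f=2\db^2f .
\end{equation}
The next lemma is the classical link between the three equations, with $w$ as the Airy stress function.

\begin{lemma}\label{lem-airy}
Let $a,b$ be as in \eqref{plate}, where we also allow $b\equiv0$, and let $\mu=1/a$. Suppose that $u\in H^1_{\rm loc}$ and a real $w\in H^2_{\rm loc}$ satisfy
\begin{equation}\label{airy}
\db u=-a\,\db^2w,\qquad\re\pa u=b\,\pa\db w .
\end{equation}
Then $w$ solves \eqref{plate}, and $\bu$ solves \eqref{sys} with $\bg=0$ and $p=\mu\dv\bu-2\pa\db w$. Relation {\rm(S)} holds if $b\equiv0$. Otherwise {\rm(L)} holds with $\lambda=1/b-1/a$.

Conversely, for every solution $w$ of \eqref{plate} in a disc, there is $u\in H^1_{\rm loc}$ satisfying \eqref{airy} in this disc.
\end{lemma}

\begin{proof}
The stress is $2\mu\varepsilon(\bu)-pI=2\mu\dev\varepsilon(\bu)+2(\pa\db w)I$. By \eqref{dict} and \eqref{airy}, its divergence is $4\pa(\mu\db u)+4\pa\db^2w=0$. The relation $\dv\bu=2b\,\pa\db w$ gives (S) or (L).

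Put $f=-a\,\db^2w$ and $g=b\,\pa\db w$. By \eqref{dict}, equation \eqref{plate} reads
\begin{equation}\label{compat}
\re\pa(\pa f-\db g)=0 .
\end{equation}
This holds if $f=\db u$ and $g=\re\pa u$. Conversely, \eqref{compat} says that the vector field $-i(\pa f-\db g)$ is curl-free. In a disc it equals $\db k$ for a real distribution $k$, and $k\in L^2_{\rm loc}$ because $\nabla k\in H^{-1}_{\rm loc}$. Then $\db(g+ik)=\pa f$, so there is $u\in H^1_{\rm loc}$ with $\db u=f$ and $\pa u=g+ik$.
\end{proof}

We now combine the stream function and the stress function into one unknown. It satisfies the second-order Beltrami equation
\begin{equation}\label{belt}
\db^2F=\kappa\,\overline{\pa^2F},\qquad\kappa\ \text{real}.
\end{equation}

\begin{lemma}\label{lem-belt}
Let $F=\psi+iw\in C^3$, with $\psi$ and $w$ real, solve \eqref{belt} with $|\kappa|\leq\frac12$. For constants $a_0>0$ and $b\geq0$, define
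\begin{equation}\label{ua}
u=-i(a_0+b)\db\psi+b\,\db w,\qquad a=(a_0+b)\frac{1+\kappa}{1-\kappa}-b .
\end{equation}
Then \eqref{airy} holds.
\end{lemma}

\begin{proof}
Since $\overline{\pa^2F}=\db^2\psi-i\db^2w$, equation \eqref{belt} means $(1-\kappa)\db^2\psi=-i(1+\kappa)\db^2w$. This gives the first equation in \eqref{airy}. The second holds because $\pa\db\psi$ and $\pa\db w$ are real.
\end{proof}

\begin{remark}
For $b=0$, formula \eqref{ua} says that $\bu$ is a multiple of $(\psi_y,-\psi_x)^T$, as in \cite{LWY}. The passage from $b=0$ to $b>0$ is the shift of compliances of Cherkaev, Lurie and Milton \cite{CLM}.
\end{remark}

\section{Unique continuation under Osgood's condition}\label{sec-3}

In this section, $d\geq2$ and $\omega$ satisfies \eqref{osgood}. We prove one Carleman estimate for each of \eqref{dec1} and \eqref{dec2}, and then combine them.

\subsection{Carleman estimates}

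Let $A=\{\frac12<|x|<4\}$ and $t=\log(4/|x|)$. We choose parameters with
\begin{equation}\label{param}
\gamma\geq20,\qquad\tau_0\geq5,\qquad\gamma^2\omega(1/\tau_0)\leq1 .
\end{equation}
By \eqref{osgood}, the relation $\int_{1/\tau(t)}^{1/\tau_0}dr/\omega(r)=\gamma t$ defines an increasing $C^1$ function $\tau(t)\geq\tau_0$ for all $t\geq0$. Set
\[
\delta=\omega(1/\tau)^{1/2},\qquad\varphi=\int_0^t\tau(s)\,ds,\qquad\|f\|_\varphi=\|e^\varphi f\|_{L^2(A)} .
\]
Then $\tau'=\gamma\delta^2\tau^2$ and $\gamma\delta\leq1$. We regard $\tau,\delta,\varphi$ as functions on $A$. Since $|\nabla t|\leq2$ and $r\omega'(r)\leq\omega(r)$, we have almost everywhere
\begin{equation}\label{wprop}
|\nabla\varphi|\leq2\tau,\qquad|\nabla(1/\tau)|\leq2\delta\leq\tfrac1{10},\qquad|\nabla\delta|\leq\gamma\delta^3\tau\leq\delta^2\tau,\qquad\delta^2\tau\geq\omega(1).
\end{equation}

\begin{lemma}\label{lem-c1}
For every Clifford-valued $f\in H^1$ with compact support in $A$,
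\begin{equation}\label{c1}
\sqrt\gamma\,\big\|\delta(|\nabla f|+\tau|f|)\big\|_\varphi\leq C\|Df\|_\varphi .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $f$ is smooth. Let $\Gamma=\sum_{j<k}e_je_k(x_j\pa_k-x_k\pa_j)$. This operator acts only in the angular variables. It is symmetric on $L^2(\mathbb S^{d-1})$, since each term is a product of two commuting skew-symmetric operators. The Clifford relations give $xD=-x\cdot\nabla+\Gamma=\pa_t+\Gamma$. Hence $g=e^\varphi f$ satisfies
\[
|x|\,e^\varphi|Df|=|(\pa_t+\Gamma-\tau)g| .
\]
In $L^2(\R\times\mathbb S^{d-1})$, integration by parts in $t$ yields
\[
\|(\pa_t+\Gamma-\tau)g\|^2=\|\pa_tg\|^2+\|(\Gamma-\tau)g\|^2+\int\tau'|g|^2\geq\gamma\|\delta\tau g\|^2 .
\]
On $A$, this norm is equivalent to that of $L^2(dx)$. Thus $\sqrt\gamma\|\delta\tau f\|_\varphi\leq C\|Df\|_\varphi$. Next, \eqref{Dgrad} for $e^\varphi\delta f$ and \eqref{wprop} give
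\[
\|\delta\nabla f\|_\varphi\leq\|\delta Df\|_\varphi+6\|\delta\tau f\|_\varphi .
\]
Since $\sqrt\gamma\,\delta\leq1$, the estimate \eqref{c1} follows.
\end{proof}

\begin{lemma}\label{lem-c2}
Let $\gamma$ be sufficiently large, depending only on $d$. If $Q,f_0,\dots,f_d\in L^2$ are supported in $\{1\leq|x|\leq3\}$ and $DQ=f_0+\sum_{j\geq1}\pa_jf_j$, then
\begin{equation}\label{c2}
\|\delta Q\|_\varphi\leq C\Big(\|f_0/\tau\|_\varphi+\sum_{j\geq1}\|f_j\|_\varphi\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Vitali's lemma, we cover $\{1\leq|x|\leq3\}$ by finitely many balls $B^k$ of radius $1/\tau(x_k)$, with centers $x_k$ in this set, such that the balls $\frac15B^k$ are disjoint. By \eqref{param} and \eqref{wprop}, the balls $2B^k$ lie in $A$ and have bounded overlap. On each of them, $\tau$ and $e^\varphi$ vary by at most a factor $C$.

Using a measurable partition, write $f_j=\sum_kf_{j,k}$ for $j\geq1$, where the $f_{j,k}$ are restrictions of $f_j$ to disjoint subsets of the balls $B^k$. Define
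\[
h_k=\sum_{j\geq1}D\pa_j(-\Delta)^{-1}f_{j,k}.
\]
Then $Dh_k=\sum_j\pa_jf_{j,k}$, and $\|h_k\|_{L^2}\leq\sum_j\|f_{j,k}\|_{L^2}$ by Plancherel's theorem. Choose $\eta_k\in C_c^\infty(2B^k)$ with $\eta_k=1$ on $\frac32B^k$, $0\leq\eta_k\leq1$ and $|\nabla\eta_k|\leq C\tau(x_k)$. The functions $H=\sum_k\eta_kh_k$ and $r=\sum_k(D\eta_k)h_k$ satisfy
\begin{equation}\label{H}
DH=\sum_{j\geq1}\pa_jf_j+r,\qquad\|H\|_\varphi+\|r/\tau\|_\varphi\leq C\sum_{j\geq1}\|f_j\|_\varphi .
\end{equation}
Since $D(Q-H)=f_0-r\in L^2$, the function $Q-H$ belongs to $H^1$. It has compact support in $A$. Lemma \ref{lem-c1} for $(Q-H)/\tau$, together with $|\nabla(1/\tau)|\leq2\delta$, gives
\[
\sqrt\gamma\,\|\delta(Q-H)\|_\varphi\leq C\|(f_0-r)/\tau\|_\varphi+C\|\delta(Q-H)\|_\varphi .
\]
For large $\gamma$ the last term is absorbed. Now \eqref{c2} follows from \eqref{H} and $\delta\leq1$.
\end{proof}

\subsection{The uniqueness theorem}

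We allow a lower-order term $\bg$ such that, on each compact subset of $\Omega$,
\begin{equation}\label{lower}
|\bg|\leq C(|\bu|+|\nabla\bu|).
\end{equation}

\begin{lemma}\label{lem-ball}
Let $\overline{B_4}\subset\Omega$ and $\mu\in C^\omega_{\rm loc}(\Omega)$. If $(\bu,p)$ satisfies \eqref{sys}, \eqref{close} and \eqref{lower}, and $\bu=0$ in $B_1$, then $\bu=0$ in $B_2$.
\end{lemma}

\begin{proof}
In case (L), $p=0$ in $B_1$. In case (S), $p$ is constant in $B_1$, and we subtract this constant. So the function $G$ of Lemma \ref{lem-dec} vanishes in $B_1$.

Let $\rho_s$ be a standard mollifier supported in $B_s$, and set $\tilde\mu(x)=(\mu*\rho_{1/\tau(x)})(x)$ for $\frac12<|x|<\frac72$. The first derivatives of $(\mu*\rho_s)(x)$ in $x$ and in $s$ are bounded by $C\omega(s)/s$. Hence, by \eqref{wprop},
\begin{equation}\label{mut}
|\mu-\tilde\mu|\leq C\delta^2,\qquad|\nabla\tilde\mu|\leq C\delta^2\tau .
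\end{equation}
Fix $\eta\in C_c^\infty(B_3)$ with $\eta=1$ in $B_{5/2}$, and define
\[
U=\eta\bu,\qquad R=(|\bu|+|\nabla\bu|+|G|)\,1_{\{5/2\leq|x|\leq3\}},\qquad X=\big\|\delta^2(|\nabla U|+\tau|U|)\big\|_\varphi .
\]

By \eqref{dec1}, we have $D(\eta G)=f_0+\sum_{j\geq1}\pa_jf_j$, where $f_j=\eta(\mu-\tilde\mu)T_j$ and
\[
f_0=\eta\bg+\eta\sum_j(\pa_j\tilde\mu)T_j+(D\eta)G-\sum_j(\pa_j\eta)(\mu-\tilde\mu)T_j .
\]
We have $|T_j|\leq C|\nabla\bu|$ and $1/\tau\leq C\delta^2$. So \eqref{lower} and \eqref{mut} imply
\[
|f_0|/\tau+\sum_{j\geq1}|f_j|\leq C\delta^2(|\nabla U|+\tau|U|)+CR ,
\]
and Lemma \ref{lem-c2} gives
\begin{equation}\label{Gest}
\|\delta\eta G\|_\varphi\leq CX+C\|R\|_\varphi .
\end{equation}
Next, we apply Lemma \ref{lem-c1} to $\delta U$. By $|\nabla\delta|\leq\delta^2\tau$, \eqref{dec2} and \eqref{Gest},
\[
\sqrt\gamma\,X\leq C\|D(\delta U)\|_\varphi\leq C\|\delta\eta G\|_\varphi+CX+C\|R\|_\varphi\leq CX+C\|R\|_\varphi .
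\]
We fix $\gamma$ so large that $X\leq C\|R\|_\varphi$. Recall that $\delta^2\tau\geq\omega(1)$. The values of $\varphi$ on $\{|x|\leq2\}$ exceed those on $\{|x|\geq5/2\}$ by at least $\tau_0\log(5/4)$. Therefore
\[
\|\bu\|_{L^2(B_2)}\leq C(4/5)^{\tau_0}\|R\|_{L^2} .
\]
Letting $\tau_0\to\infty$, which is compatible with \eqref{param}, completes the proof.
\end{proof}

\begin{theorem}\label{thm-ucp}
Let $d\geq2$, let $\omega$ satisfy \eqref{osgood}, and let $\mu\in C^\omega_{\rm loc}(\Omega)$. If $(\bu,p)$ satisfies \eqref{sys}, \eqref{close} and \eqref{lower}, and $\bu$ vanishes in a nonempty open subset of $\Omega$, then $\bu=0$ in $\Omega$.
\end{theorem}

\begin{proof}
Let $O$ be the largest open subset in which $\bu=0$. If $O\neq\Omega$, connectedness gives a point $x_1\in\Omega\cap\pa O$. Take $x_0\in O$ with $5|x_0-x_1|<\dist(x_1,\R^d\setminus\Omega)$, and let $r=\dist(x_0,\Omega\setminus O)$. The closed ball of radius $4r$ about $x_0$ lies in $\Omega$. The hypotheses are preserved by translations and dilations. So Lemma \ref{lem-ball} shows that the ball of radius $2r$ about $x_0$ lies in $O$, which contradicts the definition of $r$.
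\end{proof}

\begin{corollary}\label{cor-plate}
If $\omega$ satisfies \eqref{osgood} and $a\in C^\omega_{\rm loc}(\Omega)$, then \eqref{plate} has the UCP.
\end{corollary}

\begin{proof}
Suppose that $w$ vanishes in a nonempty open subset of a disc $B\subset\Omega$. Lemma \ref{lem-airy} gives a solution $\bu$ of the Lam\'e system in $B$, with $\mu=1/a$ and $\lambda+2\mu=1/a+1/b$. By \eqref{airy}, it coincides with an infinitesimal rigid motion in a smaller disc. Applying Theorem \ref{thm-ucp} to the difference, we get $\varepsilon(\bu)=0$ in $B$. Hence $\nabla^2w=0$, and so $w=0$ in $B$. The conclusion follows by connectedness.
\end{proof}

\section{Counterexamples on graded layers}\label{sec-4}

In this section, $d=2$ and we work with \eqref{belt}. For $\kappa=0$, the functions $e^{iNz}$ are solutions that decay as $y$ increases. We first pass from $e^{iNz}$ to a multiple of $e^{i(N+1)z}$ in a layer of fixed height, with $\kappa=O(N^{-2})$. We then stack rescaled copies of these layers.

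Let $\mathbb T=\R/2\pi\mathbb Z$ and $f^*(x,y)=\overline{f(-x,y)}$. We call $f$ \emph{symmetric} if $f^*=f$. The map $f\mapsto f^*$ commutes with products, with complex conjugation, and with $i\pa$ and $i\db$. The imaginary part of a symmetric function is odd in $x$.

\subsection{An approximate transition}

Let $N$ be a large integer, $h=1/N$ and $E=e^{2iNx}$. For $F=e^{iNz}W$, we have $\pa^2F=-N^2e^{iNz}(1-ih\pa)^2W$. Since $\overline{e^{iNz}}=E^{-1}e^{iNz}$, equation \eqref{belt} with $\kappa=h^2q$ becomes
\begin{equation}\label{EWq}
\maE(W,q):=\db^2W+qE^{-1}\,\overline{(1-ih\pa)^2W}=0 .
\end{equation}

Let $\theta(y)$ be the convolution of $\min\{1,(y-2)_+\}$ with an even nonnegative mollifier supported in $[-\frac1{10},\frac1{10}]$. Define
\[
\Phi=1-\theta+\theta e^{iz+2},\qquad J=\{|y-2|\leq\tfrac1{10}\}\cup\{|y-3|\leq\tfrac1{10}\}\subset\mathbb T\times\R .
\]
Then $\Phi=1$ below $J$ and $\Phi=e^{iz+2}$ above $J$. The function $\db^2\Phi=\frac14\theta''(1-e^{iz+2})$ is supported in $J$. We have $\theta\leq\frac1{10}$ in the first strip of $J$ and $\theta\geq\frac9{10}$ in the second. Hence
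\begin{equation}\label{Phi}
|\Phi|\geq\min\big\{0.9-0.1e^{0.1},\ 0.9e^{-1.1}-0.1\big\}>\tfrac16\quad\text{in }J .
\end{equation}
The zeros of $\Phi$ thus lie between the two strips, where no correction is needed.

Let $\maP$ be the set of finite sums
\[
\sum_{j\geq0}\sum_{l\in\mathbb Z}f_{j,l}(x,y)\,h^jE^l,
\]
where the $f_{j,l}$ are smooth symmetric functions on $\mathbb T\times\R$, supported in $J$ and independent of $N$. This set is closed under sums, products and conjugation, and by \eqref{Phi} under division by $\overline\Phi$. Since $h\pa E=h\db E=iE$, it is also preserved by $ih\pa$ and $ih\db$. The derivatives of order $j$ of a fixed element of $\maP$ are $O(N^j)$.

\begin{lemma}\label{lem-formal}
For every integer $k\geq0$, there are $W_k\in\Phi+h^2\maP$ and a real $q_k\in\maP$ such that $\maE(W_k,q_k)\in h^k\maP$.
\end{lemma}

\begin{proof}
We take $W_0=\Phi$ and $q_0=0$, and argue by induction. Write
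\[
\maE(W_k,q_k)=h^k\sum_lr_lE^l\quad\text{modulo }h^{k+1}\maP ,
\]
where the $r_l$ are independent of $N$. Put
\[
c=-r_0/\overline\Phi,\qquad q_{k+1}=q_k+h^k(cE+\bar cE^{-1}).
\]
This function is real and belongs to $\maP$. Since $(1-ih\pa)^2W_k$ equals $\Phi$ up to terms containing a factor $h$, the residual changes by $h^k(c+\bar cE^{-2})\overline\Phi$ modulo $h^{k+1}\maP$. The term with $l=0$ cancels, so that
\[
\maE(W_k,q_{k+1})=h^k\sum_{l\neq0}r_l'E^l\quad\text{modulo }h^{k+1}\maP .
\]
Now let
\[
W_{k+1}=W_k+h^{k+2}\sum_{l\neq0}l^{-2}r_l'E^l .
\]
We have $h^2\db^2(r_l'E^l)=-l^2r_l'E^l$ modulo $h\maP$. The second term of \eqref{EWq} changes only by an element of $h^{k+2}\maP$. Hence $\maE(W_{k+1},q_{k+1})\in h^{k+1}\maP$.
\end{proof}

\subsection{An exact transition}

From now on, we fix $q=q_9$. We first correct $W_9$ without changing the coefficient.

\begin{lemma}\label{lem-lin}
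For large $N$, there is a smooth symmetric function $Y$ on $\Sigma=\mathbb T\times(-1,6)$ such that $\maE(W_9+Y,q)=0$ and
\begin{equation}\label{Yest}
|\nabla^jY|\leq CN^{j-8}\quad\text{for }0\leq y\leq5,\quad0\leq j\leq5 .
\end{equation}
\end{lemma}

\begin{proof}
We use H\"ormander's weighted method \cite{Ho}. For $s\geq1$, the operator $L=e^{sy^2}\pa\,e^{-sy^2}=\pa+isy$ satisfies $L^*L-LL^*=s$. Hence
\[
\sqrt s\,\|e^{sy^2}f\|_{L^2}\leq\|e^{sy^2}\pa f\|_{L^2}\qquad\forall f\in C_c^\infty(\Sigma).
\]
By duality, $\db$ has a linear right inverse $T$ of norm at most $s^{-1/2}$ on the space $L^2(\Sigma,e^{-2sy^2}dx\,dy)$. Since $\db^2T^2g=g$, interior elliptic regularity gives
\[
\|T^2g\|_{H^2(J)}\leq C_s\|g\|_{L^2(\Sigma)}.
\]
The function $q$ is supported in $J$ and bounded independently of $N$. So the real-linear operator
\[
\mathcal Kg=qE^{-1}\,\overline{(1-ih\pa)^2T^2g}
\]
has norm at most $C/s+C_sh$ on the weighted space, with $C$ independent of $s$. We fix $s$ large and then take $N$ large, so that this norm is at most $\frac12$.

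Let $r=\maE(W_9,q)\in h^9\maP$ and $Y=-T^2(I+\mathcal K)^{-1}r$. Then $Y\in H^2_{\rm loc}(\Sigma)$,
\[
\maE(Y,q)=-r,\qquad\|Y\|_{L^2(\Sigma)}\leq CN^{-9}.
\]
The operator $\maE(\cdot,q)$ is real-linear and commutes with $*$. Thus $\maE(W_9+Y,q)=0$, and we may replace $Y$ by $\frac12(Y+Y^*)$.

In the variable $\zeta=Nz$, the equation for $Y$ reads
\[
\db_\zeta^2Y+h^2qE^{-1}\,\overline{(1-i\pa_\zeta)^2Y}=-h^2r .
\]
For large $N$, this is a uniformly elliptic real system whose coefficients have $\zeta$-derivatives bounded independently of $N$. The $\zeta$-derivatives of the right-hand side are $O(N^{-11})$. The $L^2$ norm of $Y$ on a unit disc in the $\zeta$-plane is $O(N^{-8})$. Interior elliptic estimates on these discs show that $Y$ is smooth and satisfies \eqref{Yest}.
\end{proof}

The solution $e^{iNz}(W_9+Y)$ is very close to a single mode at each end of the layer. The next lemma makes it equal to that mode. For a positive integer $M$, let
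\[
Z_M=(\R/2\pi M\mathbb Z)\times(-1,2),\qquad S=\{0\leq y\leq1\}\subset Z_M .
\]

\begin{lemma}\label{lem-glue}
Let $M$ be large. Suppose that $f\in H^5(Z_M)$ is symmetric, $\|f\|_{H^5}\leq M^{-7}$, and $\db^2f$ is supported in $S$. Then there are $g\in C^3(Z_M)$ and a real $\kappa\in C^1(Z_M)$ such that $F=e^{iz}+g$ solves \eqref{belt}, and
\[
g=f\ \text{ and }\ \kappa=0\quad\text{outside }S,\qquad\|g\|_{C^3}+\|\kappa\|_{C^1}\leq CM^{-4}.
\]
\end{lemma}

\begin{proof}
We look for $g=f+e^{-iz}V$, where $V\in H^5(Z_M)$ is symmetric and supported in $S$, such that $\pa^2F\,\db^2F$ is real. Since $\pa^2F=\pa^2g-e^{iz}$ and $\db^2F=\db^2g$, this condition is
\begin{equation}\label{fix}
\im\db^2V=\im\big(\pa^2g\,\db^2g-e^{iz}\db^2f\big)=:\mathcal N(V).
\end{equation}
The space $H^3(Z_M)$ is an algebra, and we have $H^3\subset C^1$ and $H^5\subset C^3$, with constants independent of $M$. The function $\mathcal N(V)$ belongs to $H^3$, is odd in $x$, and is supported in $S$. By Lemma \ref{lem-inv}, the operator $\im\db^2$ has a right inverse $\mathcal R$ on such functions. Its values are symmetric and supported in $S$, and its norm from $H^3$ to $H^5$ is at most $CM^3$.

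On the ball $\|V\|_{H^5}\leq C_1M^{-4}$, we have
\[
\|\mathcal R\mathcal N(V)\|_{H^5}\leq CM^3\big(M^{-7}+(1+C_1)^2M^{-8}\big),
\]
and the Lipschitz constant of $\mathcal R\mathcal N$ is at most $C(1+C_1)/M$. For $C_1=2C$ and large $M$, the map $\mathcal R\mathcal N$ is therefore a contraction of this ball into itself. Its fixed point solves \eqref{fix}.

Now $\|g\|_{C^3}\leq CM^{-4}$, so $|\pa^2F|$ is bounded below. The function
\[
\kappa=\frac{\db^2F}{\overline{\pa^2F}}=\frac{\pa^2F\,\db^2g}{|\pa^2F|^2}
\]
is real and has the stated properties.
\end{proof}

\begin{lemma}\label{lem-layer}
For every sufficiently large integer $N$, there are $F_N\in C^3(\R^2)$ and a real $\kappa_N\in C^1(\R^2)$ solving \eqref{belt} such that
\begin{enumerate}
\item[(i)] $F_N=e^{iNz}$ and $\kappa_N=0$ for $y\leq1$;
\item[(ii)] $F_N=e^2e^{i(N+1)z}$ and $\kappa_N=0$ for $y\geq\frac92$;
\item[(iii)] $|\kappa_N|\leq CN^{-2}$ and $|\nabla\kappa_N|\leq CN^{-1}$;
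\item[(iv)] $|\nabla^jF_N|\leq CN^j$ for $0\leq y\leq5$ and $0\leq j\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-lin}, the pair $F=e^{iNz}(W_9+Y)$, $\kappa=h^2q$ solves \eqref{belt} and satisfies (iii) and (iv) for $0\leq y\leq5$. Outside $J$, we have $\kappa=0$, $\db^2F=0$ and $W_9=\Phi$. Let $\eta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

Near $y=1$, we use the variable $\zeta=N(z-i)\in Z_N$, in which
\[
F=e^{-N}(e^{i\zeta}+e^{i\zeta}Y).
\]
The function $f=\eta(\im\zeta)e^{i\zeta}Y$ is symmetric, and $\db_\zeta^2f$ is supported in $S$. The area of $Z_N$ is $6\pi N$, so \eqref{Yest} gives $\|f\|_{H^5(Z_N)}\leq CN^{-15/2}\leq N^{-7}$. Lemma \ref{lem-glue} provides a solution $e^{-N}(e^{i\zeta}+g)$ that equals $F$ above $S$ and $e^{iNz}$ below $S$. We use this solution and its coefficient in $S$, and continue by $e^{iNz}$ for $y\leq1$.

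Near $y=4$, we use $\zeta=(N+1)(z-4i)\in Z_{N+1}$, in which
\[
F=e^{2-4(N+1)}\big(e^{i\zeta}+e^{i\zeta}e^{-iz-2}Y\big).
\]
We argue in the same way with $f=(1-\eta(\im\zeta))e^{i\zeta}e^{-iz-2}Y$ and $M=N+1$. This gives (ii).

In both strips the new coefficient is $O(N^{-4})$, and its gradient with respect to $z$ is $O(N^{-3})$. So (iii) is preserved. The bound for $g$ in Lemma \ref{lem-glue} preserves (iv).
\end{proof}

\subsection{Graded layers}

Let $\omega$ be a modulus that violates \eqref{osgood}. Define
\[
N_n=\big\lceil\omega(2^{-n})^{-1/2}\big\rceil,\qquad m_n=2^n/N_n .
\]
Then $N_n\to\infty$. We take $n_0$ so large that $\omega(2^{-n_0})\leq1$ and Lemma \ref{lem-layer} applies to all $N\geq N_{n_0}$.

\begin{algorithm}\label{alg}
Set $F=e^{i2^{n_0}z}$ and $\kappa=0$ for $y\leq0$. Start with the height $y_*=0$ and the amplitude $A_*=1$. For $n=n_0,n_0+1,\dots$, and for each $N=N_n,\dots,2N_n-1$ in turn, perform the following steps.
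\begin{itemize}
\item Step 1. In the layer $y_*\leq y\leq y_*+5/m_n$, define
\[
F(z)=A_*F_N\big(m_n(z-iy_*)\big),\qquad\kappa(z)=\kappa_N\big(m_n(z-iy_*)\big).
\]
\item Step 2. Replace $y_*$ by $y_*+5/m_n$, and $A_*$ by $A_*e^{-5N-3}$.
\end{itemize}
The layers with a given $n$ form the \emph{$n$th group}. We denote by $y_\infty$ the limit of the heights $y_*$.
\end{algorithm}

\begin{lemma}\label{lem-stack}
We have $y_\infty<\infty$. Extend $F$ and $\kappa$ by zero for $y\geq y_\infty$. Then $F\in C^3(\R^2)$, $\kappa\in C^\omega(\R^2)$, and \eqref{belt} holds in $\R^2$. Moreover, $|\kappa|\leq C\omega(2^{-n_0})$, and $\kappa$ is $C^1$ in $\{y<y_\infty\}$.
\end{lemma}

\begin{proof}
The height of the $n$th group is
\[
\frac{5N_n}{m_n}=\frac{5N_n^2}{2^n}\leq\frac{20\cdot2^{-n}}{\omega(2^{-n})}\leq40\int_{2^{-n-1}}^{2^{-n}}\frac{dr}{\omega(r)} .
\]
Since \eqref{osgood} fails, the sum $y_\infty$ of these heights is finite.

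Equation \eqref{belt} is invariant under translations, dilations and multiplication of $F$ by real constants. So it holds in each layer. Near the top $y^*=y_*+5/m_n$ of a layer, Lemma \ref{lem-layer}(ii) gives $\kappa=0$ and
\[
F=A_*e^{-5N-3}\,e^{i(N+1)m_n(z-iy^*)} .
\]
By Lemma \ref{lem-layer}(i), the next layer begins with the same function. This is also true between groups, because $2N_nm_n=2^{n+1}=N_{n+1}m_{n+1}$. Hence $F\in C^3$ and $\kappa\in C^1$ in $\{y<y_\infty\}$.

In the $n$th group, Lemma \ref{lem-layer}(iv) gives
\[
|\nabla^jF|\leq C\,8^n\exp\Big(-5\sum_{n_0\leq k<n}N_k^2\Big),\qquad0\leq j\leq3 .
\]
The right-hand side tends to zero because $N_k\to\infty$. Therefore the extension of $F$ by zero is $C^3$, and \eqref{belt} holds everywhere.

Finally, let $\tilde\kappa$ be the restriction of $\kappa$ to one layer of the $n$th group, extended by zero. It is a $C^1$ function, and by Lemma \ref{lem-layer}(iii),
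\[
|\tilde\kappa|\leq CN_n^{-2}\leq C\omega(2^{-n}),\qquad|\nabla\tilde\kappa|\leq Cm_n/N_n\leq C2^n\omega(2^{-n}).
\]
For $r=|z-z'|$, the monotonicity of $\omega(r)$ and of $\omega(r)/r$ yields
\[
|\tilde\kappa(z)-\tilde\kappa(z')|\leq C\omega(2^{-n})\min\{1,2^nr\}\leq C\omega(r).
\]
At most two layers contribute to $\kappa(z)-\kappa(z')$. Hence $\kappa\in C^\omega(\R^2)$.
\end{proof}

\begin{theorem}\label{thm-counter}
Let $\omega$ be a modulus with $\int_0^1dr/\omega(r)<\infty$, and let $a_0>0$, $b\geq0$ and $\vartheta\in(0,a_0)$ be constants. Then there are
\[
a\in C^\omega(\R^2),\qquad\bu\in[C^2(\R^2)]^2,\qquad w\in C^3(\R^2),
\]
with $|a-a_0|\leq\vartheta$ and $a=a_0$ outside a horizontal strip, such that the following hold.
\begin{enumerate}
\item[(i)] If $b=0$, then $\bu$ solves the Stokes system with $\mu=1/a$, $\bg=0$ and a $C^1$ pressure.
\item[(ii)] If $b>0$, then $\bu$ solves the Lam\'e system with $\mu=1/a$, $\lambda=1/b-1/a$ and $\bg=0$, and $w$ solves the plate equation \eqref{plate}.
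\item[(iii)] The support of $\bu$ is the half-plane $\{y\leq0\}$. If $b>0$, the same is true of $w$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $F=\psi+iw$ and $\kappa$ from Lemma \ref{lem-stack}, translated so that $y_\infty=0$. Define $u$ and $a$ by \eqref{ua}. For large $n_0$, we have $|\kappa|\leq\frac12$ and $|a-a_0|\leq\vartheta$, and both $a$ and $1/a$ belong to $C^\omega(\R^2)$. Lemmas \ref{lem-belt} and \ref{lem-airy} give (i) and (ii).

Both $\bu$ and $w$ vanish for $y\geq0$. Below the first layer, $w$ is a nonzero multiple of $\im e^{i2^{n_0}z}$, so that $\db u=-a\,\db^2w\neq0$ there. The coefficient $a$ is locally Lipschitz in $\{y<0\}$. By Theorem \ref{thm-ucp}, $\bu$ cannot vanish in a nonempty open subset of this half-plane. If $b>0$, Corollary \ref{cor-plate} gives the same conclusion for $w$. This proves (iii).
\end{proof}

\begin{remark}
A scalar planar equation leads to the first-order Beltrami equation $\db F=\kappa\overline{\pa F}$, whose solutions obey the argument principle. Their winding number cannot increase in the direction of decay. For \eqref{belt}, the kernel of $\db^2$ contains $ye^{iNz}$ as well as $e^{iNz}$. This is why the profile $\Phi$ can exchange two modes in a region where $\kappa=0$.
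\end{remark}

\section{The threshold and examples}\label{sec-5}

We now combine the results of Sections \ref{sec-3} and \ref{sec-4}.

\begin{corollary}\label{cor-main}
Let $d\geq2$ and let $\omega$ be a modulus. The following statements are equivalent.
\begin{enumerate}
\item[(i)] $\int_0^1dr/\omega(r)=\infty$.
\item[(ii)] Every Stokes system in dimension $d$ with $\mu\in C^\omega$ has the UCP.
\item[(iii)] Every Lam\'e system in dimension $d$ with $\mu\in C^\omega$ and $\lambda\in L^\infty$ has the UCP.
\item[(iv)] Every Lam\'e system in dimension $d$ with $\mu,\lambda\in C^\omega$ and $\lambda>0$ has the UCP.
\item[(v)] Every plate equation \eqref{plate} with $a,b\in C^\omega$ has the UCP.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm-ucp} and Corollary \ref{cor-plate}, statement (i) implies the others. If (i) fails, Theorem \ref{thm-counter} gives planar counterexamples to (ii)--(v). For (iv), we take $0<b<a_0-\vartheta$. If $d\geq3$, we regard all functions as independent of $x_3,\dots,x_d$ and set $u_3=\dots=u_d=0$. The first two equations of \eqref{sys} and the relation \eqref{close} are unchanged, and the other equations hold trivially.
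\end{proof}

\begin{example}
Let $\omega(r)=r\log^\sigma(1/r)$ for small $r$, where $\sigma\geq0$. Then $C^\omega$ coefficients guarantee the UCP if and only if $\sigma\leq1$. For $\sigma=2$, the coefficient in Theorem \ref{thm-counter} belongs to $C^{0,\alpha}(\R^2)$ for every $\alpha<1$. Hence the Lipschitz hypothesis in \cite{LW,Es,LNUW} cannot be replaced by any H\"older condition. In particular, the planar theorem for bounded measurable coefficients \cite{BN,Al} does not extend to any of the three equations.
\end{example}

\begin{example}
Let $\bu$ and the coefficients be those of Theorem \ref{thm-counter}, restricted to the unit disc. Let $O$ be any smooth obstacle whose closure lies in the open upper half-disc. Both $\bu$ and its stress vanish near $\overline O$. So $\bu$ satisfies the Dirichlet condition and the traction-free condition on $\pa O$. The nontrivial pair of boundary values and tractions of $\bu$ on the unit circle is therefore consistent with every such obstacle or cavity, and with its absence.
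\end{example}

\begin{remark}
Theorem \ref{thm-ucp} concerns solutions that vanish in an open set. The papers \cite{LW,Es,LNUW,DLW} prove, for their classes of coefficients, the stronger statement that a nonzero solution cannot vanish to infinite order at a point. Theorem \ref{thm-counter} shows that \eqref{osgood} is also necessary for a modulus to guarantee this stronger property. We do not claim that it is sufficient.
\end{remark}

\appendix

\section{A right inverse that preserves supports}\label{app}

We construct here the operator used in Lemma \ref{lem-glue}. The sets $Z_M$ and $S$ are those defined before that lemma.

\begin{lemma}\label{lem-inv}
There is a real-linear operator $\mathcal R$ with the following property. If $\phi\in H^3(Z_M)$ is real, odd in $x$ and supported in $S$, then $V=\mathcal R\phi$ is symmetric and supported in $S$, and
\[
\im\db^2V=\phi,\qquad\|V\|_{H^5(Z_M)}\leq CM^3\|\phi\|_{H^3(Z_M)} .
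\]
\end{lemma}

\begin{proof}
Write $\phi=-\frac14\sum_\xi\phi_\xi(y)\sin\xi x$, where $\xi$ runs over the positive multiples of $1/M$. We look for
\[
V=\sum_\xi\big(P_\xi(y)e^{i\xi x}+Q_\xi(y)e^{-i\xi x}\big),
\]
with real $P_\xi,Q_\xi$ supported in $[0,1]$. Such a function is symmetric. Dropping the index $\xi$, we find that $\im\db^2V=\phi$ reduces to the equations
\begin{equation}\label{ode}
(\pa_y+\xi)^2P-(\pa_y-\xi)^2Q=\phi .
\end{equation}
Set $\|f\|_{k,\xi}=\sum_{j\leq k}(1+\xi)^{k-j}\|\pa_y^jf\|_{L^2(-1,2)}$. By Parseval's identity, it suffices to solve \eqref{ode} linearly with
\begin{equation}\label{odeest}
\|P\|_{5,\xi}+\|Q\|_{5,\xi}\leq CM^3\|\phi\|_{3,\xi} .
\end{equation}
By a fixed partition of unity, we may assume that $\phi$ is supported in $[0,\frac23]$ or in $[\frac13,1]$. The reflection $y\mapsto1-y$, combined with $(P,Q)\mapsto(-Q,-P)$, reduces the second case to the first.

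Let $\mathcal If(y)=\int_{-1}^ye^{-\xi(y-t)}f(t)\,dt$. This operator has norm at most $C/(1+\xi)$ on $L^2(-1,2)$, and $\pa_y\mathcal If=f-\xi\mathcal If$. Hence $\|\mathcal If\|_{k+1,\xi}\leq C\|f\|_{k,\xi}$. The function
\[
P_0(y)=\mathcal I^2\phi(y)=\int_{-1}^y(y-t)e^{-\xi(y-t)}\phi(t)\,dt
\]
vanishes for $y\leq0$, solves $(\pa_y+\xi)^2P_0=\phi$, and satisfies $\|P_0\|_{5,\xi}\leq C\|\phi\|_{3,\xi}$.

Let $\eta$ be a smooth function equal to $1$ for $y\leq\frac34$ and to $0$ for $y\geq\frac78$. Then
\[
r=\phi-(\pa_y+\xi)^2(\eta P_0)
\]
is supported in $[\frac34,\frac78]$. On this interval, $y-t\geq\frac1{12}$ for all $t$ in the support of $\phi$. So $r$ is smooth, and
\begin{equation}\label{rest}
\|r\|_{6,\xi}\leq C(1+\xi)^8e^{-\xi/12}\|\phi\|_{L^2}\leq C\|\phi\|_{L^2}.
\end{equation}
We remove $r$ by means of the polynomial identity
\[
(\pa_y+\xi)^2(2\xi-\pa_y)+(\pa_y-\xi)^2(2\xi+\pa_y)=4\xi^3 .
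\]
It shows that
\[
P=\eta P_0+\frac{(2\xi-\pa_y)r}{4\xi^3},\qquad Q=-\frac{(2\xi+\pa_y)r}{4\xi^3}
\]
solve \eqref{ode}. These functions are real and supported in $[0,1]$. Since $\xi\geq1/M$, the estimate \eqref{odeest} follows from \eqref{rest} and the bound for $P_0$.
\end{proof}

\end{document}
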